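\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}

\title[Harmonic Curvature on Spheres]
{Non-Einstein Metrics with Harmonic Curvature on Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every sufficiently large $n$ the sphere $\Sp^n$ carries a metric with harmonic curvature which is not Einstein. Thus Bourguignon's question, whether harmonic curvature forces the Ricci tensor to be parallel, has a negative answer even on spheres. The metrics are doubly warped products with three distinct Ricci eigenvalues. They are obtained by joining a round sphere to a product $\Sp^3\times\Sp^{n-3}$ through a thin neck, whose size is fixed by a balancing condition.
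\end{abstract}

\maketitle

\section{Introduction}
A Riemannian manifold $(M^n,g)$ has \emph{harmonic curvature} if its curvature tensor is divergence free, that is, if its Levi-Civita connection is a Yang--Mills connection. By the second Bianchi identity, this means that the Ricci tensor is a Codazzi tensor:
\begin{equation}\label{codazzi}
(\nabla_U Ric)(V,W)=(\nabla_V Ric)(U,W).
\end{equation}
For $n\ge4$ it is equivalent to require that the Weyl tensor be harmonic and the scalar curvature $R$ be constant. Metrics with parallel Ricci tensor satisfy \eqref{codazzi}, and Bourguignon asked whether they are the only solutions on a compact manifold; see \cite{De1} and \cite[Chapter 16]{Be}.

The answer depends on the topology. Bourguignon \cite{Bo} showed that on a compact oriented four-manifold with nonzero signature every solution is Einstein. On the other hand, all locally conformally flat metrics of constant scalar curvature are solutions, and so are products of solutions. Derdzi\'nski found examples with nonparallel Ricci tensor on bundles over the circle \cite{De1,De2} and on $\Sp^2$-bundles over surfaces \cite{De3}. Derdzi\'nski and Piccione \cite{DP2} constructed warped products over closed surfaces, among them simply connected examples on $\Sp^2\times\Sp^p$. A discussion of the known compact examples can be found in \cite{DP1}.

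None of these constructions gives anything new on a sphere. Indeed, $\Sp^n$ is simply connected and is not a product, and a locally conformally flat metric of constant scalar curvature on $\Sp^n$ is round, by the theorems of Kuiper \cite{Ku} and Obata \cite{Ob}. The last fact shows that every solution on $\Sp^3$ is round. There are also many rigidity theorems under curvature assumptions. For instance, a solution on $\Sp^n$ with nonnegative sectional curvature is Einstein \cite{BE}, and one with positive curvature operator is round \cite{Ta}; see \cite{LP} for recent progress. Since spheres can carry Einstein metrics which are not round \cite{Bh}, Bourguignon's question takes the following form.

\medskip
\noindent\textbf{Main Question}.
\emph{Is every metric with harmonic curvature on $\Sp^n$ an Einstein metric?}
\medskip

To our knowledge this has been open for every $n\ge4$. We answer it in all large dimensions.

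\begin{theorem}\label{main}
There is an integer $n_0$ such that, for every $n\ge n_0$, the standard sphere $\Sp^n$ carries a smooth metric with harmonic curvature and positive scalar curvature whose Ricci tensor is not parallel. This metric is not locally conformally flat.
\end{theorem}

The metrics are invariant under $O(3)\times O(n-2)$, and can be described more precisely.

\begin{theorem}\label{precise}
The metric in Theorem \ref{main} can be chosen of the form
\[
g=dt^2+a^2(t)\,g_{\Sp^2}+b^2(t)\,g_{\Sp^{n-3}},\qquad 0\le t\le T,\quad a(0)=b(T)=0,
\]
with $R=n(n-1)$ and with the following properties.

\smallskip
{\rm (i)} The Ricci tensor has three distinct eigenvalues on a nonempty open set.

\smallskip
{\rm (ii)} The function $a$ has a strict local minimum in $(0,T)$, with value
\[
\Big(\frac{6\pi}{8-\sqrt{2\pi}}+o(1)\Big)n^{-3/2}\qquad\text{as } n\to\infty .
\]
\end{theorem}

The antipodal map belongs to $O(3)\times O(n-2)$, so we also obtain the following.

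\begin{corollary}
For $n\ge n_0$, the projective space $\mathbb{RP}^n$ carries a metric with harmonic curvature and nonparallel Ricci tensor.
\end{corollary}

Our starting point is the method of F.~Li \cite{Li} for gradient Ricci solitons with harmonic Weyl tensor, which builds on work of Derdzi\'nski and of Kim \cite{Kim}. On a multiply warped product over an interval, the Codazzi equation becomes one transport equation for each Ricci eigenvalue. These equations are coupled to Riccati equations for the warping functions, and one studies their differences. Derdzi\'nski and Piccione \cite{DP1} used the same reduction, with one-dimensional fibres, to find complete noncompact examples. In \cite{Li} the soliton equation makes the system overdetermined, and the differences lead to rigidity. In our setting the differences split into two \emph{linear} systems of the same shape, one for the Ricci tensor and one for the Weyl tensor. This gives estimates which are uniform in the dimension.

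Let us explain why the dimension matters. Put $q=n-3$, and scale the round $\Sp^n$ to have radius $\sqrt q$. Consider the product $\Sp^3\times\Sp^q$ with the same scalar curvature whose second factor also has radius $\sqrt q$. Its Ricci eigenvalues are $2(1+1/q)$ and $1-1/q$. When the ratio of the two eigenvalues of such a product is exactly $2$, the radius of $\Sp^q$ can be deformed, to first order, by a linear function on $\Sp^3$. This deformation opens a neck at one pole of $\Sp^3$, which we attach to the round sphere along a great $\Sp^q$. For large $q$ the ratio misses $2$ only slightly, and the defect determines the size of the neck.

The neck is modelled on the Schwarzschild metric, as in the gluing of constant scalar curvature metrics along submanifolds \cite{Ma}; there, however, its size is a free parameter. The use of a sphere factor of very large dimension is familiar from Perelman \cite[\S6]{Pe}.

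\begin{remark}
We do not compute $n_0$. Our argument says nothing about the Main Question for $4\le n<n_0$.
\end{remark}

The plan of the paper is as follows. Section 2 collects standard facts, and Section 3 contains the integrability conditions. In Sections 4--6 we construct three families of local solutions, which are close to the product, to the round sphere and to the neck. In Section 7 we match them and prove the theorems.

\section{Preliminaries}

\subsection{Doubly warped products}
Let $q\ge2$, $n=q+3$, and let
\begin{equation}\label{metric}
g=dt^2+a^2(t)\,g_{\Sp^2}+b^2(t)\,g_{\Sp^q},
\end{equation}
where both spheres have radius one. Put $x=a'/a$ and $y=b'/b$. The indices $0,1,2$ refer to $\partial_t$, $\Sp^2$ and $\Sp^q$. The curvature operator is diagonal, with sectional curvatures
\begin{equation}\label{sec}
\begin{gathered}
K_{01}=-(x'+x^2),\qquad K_{02}=-(y'+y^2),\qquad K_{12}=-xy,\\
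K_{11}=a^{-2}-x^2,\qquad K_{22}=b^{-2}-y^2 .
\end{gathered}
\end{equation}
The Ricci eigenvalues and the scalar curvature are
\begin{equation}\label{ric}
\begin{gathered}
\lambda_0=2K_{01}+qK_{02},\qquad \lambda_1=K_{01}+K_{11}+qK_{12},\\
\lambda_2=K_{02}+2K_{12}+(q-1)K_{22},\qquad R=\lambda_0+2\lambda_1+q\lambda_2 .
\end{gathered}
\end{equation}
Differentiating \eqref{sec} gives the Bianchi identities
\begin{equation}\label{bianchi}
\begin{gathered}
K_{11}'=2x(K_{01}-K_{11}),\qquad K_{22}'=2y(K_{02}-K_{22}),\\
K_{12}'=y(K_{01}-K_{12})+x(K_{02}-K_{12}).
\end{gathered}
\end{equation}
Suppose that $a$ is smooth and odd with $|a'(0)|=1$, and that $b$ is smooth, even and positive. Then $g$ extends smoothly over $t=0$. In this case, and in the case with $a$ and $b$ exchanged, we say that $g$ \emph{closes} at $t=0$.

\subsection{Singular initial value problems}
We use the classical theorem of Briot and Bouquet in the following form.

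\begin{lemma}\label{BB}
Let $f(\sigma,v,\tau)$ and $v_0(\tau)$ be analytic vector valued functions with $f(0,v_0(\tau),\tau)=0$. Assume that no eigenvalue of $\partial_vf(0,v_0(\tau),\tau)$ is a positive integer. Then
\[
\sigma\,\frac{dv}{d\sigma}=f(\sigma,v,\tau),\qquad v(0)=v_0(\tau)
\]
has a unique analytic solution near $\sigma=0$, and it is jointly analytic in $(\sigma,\tau)$.
\end{lemma}

Indeed, the matrices $(k-\partial_vf)^{-1}$, $k\ge1$, are uniformly bounded. So, after rescaling $\sigma$, the implicit function theorem applies in the algebra of absolutely summable power series.

\section{The integrability conditions for doubly warped products with harmonic curvature}

The first lemma is the case of constant scalar curvature of the transport equations in \cite[Section 3]{Li}.

\begin{lemma}
The metric \eqref{metric} has harmonic curvature if and only if
\begin{equation}\label{transport}
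\lambda_1'=(\lambda_0-\lambda_1)x,\qquad \lambda_2'=(\lambda_0-\lambda_2)y .
\end{equation}
These equations are equivalent to
\begin{equation}\label{ode}
\begin{aligned}
K_{01}'&=x(K_{11}-K_{01})+qy(K_{12}-K_{01}),\\
K_{02}'&=2x(K_{12}-K_{02})+(q-1)y(K_{22}-K_{02}).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
If $e$ is a unit vector tangent to $\Sp^2$, then $(\nabla_{\partial_t}Ric)(e,e)=\lambda_1'$ and $(\nabla_eRic)(\partial_t,e)=(\lambda_0-\lambda_1)x$. The same holds for $\Sp^q$ with $\lambda_2$ and $y$. In an adapted orthonormal frame, the only other component of $\nabla Ric$ which can be nonzero is $\lambda_0'$. This gives \eqref{transport}, and inserting \eqref{ric} and \eqref{bianchi} gives \eqref{ode}.
\end{proof}

Where $a,b>0$, \eqref{ode} is a regular system of third order for $(a,b)$. By a \emph{solution} we mean a solution of this system. The scalar curvature of a solution is constant.

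\begin{lemma}\label{close}
Given values of the five curvatures with $K_{01}=K_{11}$, $K_{02}=K_{12}$ and $K_{22}>0$, there is a solution which closes at $t=0$ with $a(0)=0$ and has these curvatures there. It is analytic in $t$ and in the given values. The same holds with $a,b$ and the indices $1,2$ exchanged.
\end{lemma}

\begin{proof}
Equations \eqref{bianchi} and \eqref{ode} form a system $K'=x\mathcal B_1K+y\mathcal B_2K$ for the vector $K$ of the five curvatures. The constant matrix $\mathcal B_1$ has eigenvalues $0,-3$, and the given vector lies in its kernel. In the variable $\sigma=a^2$ the system reads
\[
2\sigma\frac{dK}{d\sigma}=\mathcal B_1K-\frac{\sigma K_{12}}{1-\sigma K_{11}}\,\mathcal B_2K .
\]
Let $K(\sigma)$ be given by Lemma \ref{BB}. Define $a$ and $b$ by
\[
a'=\sqrt{1-a^2K_{11}(a^2)},\quad \frac{b'}b=-\frac{aK_{12}(a^2)}{a'},\quad a(0)=0,\quad b(0)=K_{22}(0)^{-1/2}.
\]
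Then $a$ is odd and $b$ is even. The resulting metric has the prescribed $K_{11}$ and $K_{12}$. By \eqref{bianchi}, it also has the prescribed $K_{01}$, $K_{02}$ and $K_{22}$. The other case is the same, since $\mathcal B_2$ has eigenvalues $0,-(q+1)$.
\end{proof}

From now on we put $\ve=1/q$, and we normalize all solutions by
\begin{equation}\label{norm}
R=n(n-1)\ve=q+5+6\ve .
\end{equation}
We introduce the differences
\[
\begin{aligned}
D_1&=K_{11}-K_{01},& D_2&=q(K_{12}-K_{02}),\\
E_1&=K_{12}-K_{01},& E_2&=(q-1)(K_{22}-K_{02}),
\end{aligned}
\]
and the functions
\[
A=a',\quad F=-qy,\quad \psi=F/a,\quad w=1-A\psi,\quad N=a^3D_1,\quad P=a^3D_2 .
\]
Finally we define $\kappa$ by $(q-1)K_{22}=1-\ve-6\ve\kappa$. Note that $K_{12}=\ve(1-w)$, and that
\[
R=6K_{11}-4D_1-2D_2-6w-6\kappa+q+5 .
\]
Hence \eqref{norm} is equivalent to
\begin{equation}\label{constraint}
1-A^2=\frac{2N+P}{3a}+a^2(\ve+\kappa+w),
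\end{equation}
and we have
\begin{equation}\label{E}
E_1=\tfrac13(D_1-D_2)-\kappa-(1+\ve)w,\qquad E_2=(1-\ve)(w+D_2)-6\ve\kappa .
\end{equation}
In particular,
\begin{equation}\label{Esum}
E_1+E_2=\tfrac13D_1+(\tfrac23-\ve)D_2-(1+6\ve)\kappa-2\ve w .
\end{equation}
The round sphere has $N=P=\kappa=w=0$. The products $\Sp^3\times\Sp^q$ have $N=P=\psi=0$, $w=1$ and constant $\kappa$.

The values of $(a,A,\psi,N,P,\kappa)$ at one point determine $x$, $y$ and the five curvatures there, and hence the Cauchy data of the solution. Conversely, any values with $a>0$ and $6\kappa<q-1$ which satisfy \eqref{constraint} come from a normalized solution.

\begin{theorem}\label{structure}
Every normalized solution satisfies
\begin{equation}\label{first}
\begin{gathered}
a'=A,\qquad A'=\frac{N-P}{3a^2}-a(\ve+\kappa+w),\qquad \psi'=-\frac P{a^4}+\ve a\psi^2,\\
N'=a^4\psi E_1,\qquad P'=a^4\psi(E_1+E_2),\qquad \kappa'=-\tfrac13a\psi E_2 .
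\end{gathered}
\end{equation}
Moreover, the pairs
\[
\begin{aligned}
(X_1,Y_1)&=(D_1+D_2,\ 2E_1+E_2)=(\lambda_1-\lambda_0,\ \lambda_2-\lambda_0),\\
(X_2,Y_2)&=(D_1-\ve D_2,\ (1-\ve)E_1-\ve E_2)
\end{aligned}
\]
satisfy, with $\nu_1=2$ and $\nu_2=1-\ve$, the linear systems
\begin{equation}\label{linear}
X_j'=-3xX_j+FY_j,\qquad Y_j'=-\nu_jxX_j+(1+\ve)FY_j .
\end{equation}
\end{theorem}

\begin{proof}
Taking differences in \eqref{bianchi} and \eqref{ode}, we get
\[
\begin{aligned}
D_1'&=-3xD_1+FE_1,& E_1'&=(1+\ve)FE_1-x(D_1+\ve D_2),\\
D_2'&=-3xD_2+F(E_1+E_2),& E_2'&=(1+\ve)FE_2-2(1-\ve)xD_2 .
\end{aligned}
\]
This gives \eqref{linear} and the equations for $N$ and $P$. The equation for $\kappa$ is the identity for $K_{22}'$ in \eqref{bianchi}. The equation for $\psi$ follows from $D_2=xF-F'+\ve F^2$. The equation for $A$ follows from $A'=-a(K_{12}-E_1)$ and \eqref{E}.
\end{proof}

The function $X_2=K_{11}-K_{01}-K_{12}+K_{02}$ depends only on the Weyl tensor. We also note that
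\begin{equation}\label{invert}
(1+\ve)D_1=X_2+\ve X_1,\qquad (1+\ve)E_1=Y_2+\ve Y_1 .
\end{equation}
By \eqref{E} and \eqref{invert}, each of $D_i$, $E_i$, $w$, $\kappa$ is a linear combination of the $X_j$ and $Y_j$, with coefficients analytic in $\ve$ near $\ve=0$.

\medskip
\noindent\textbf{Conventions.}
We shall cut solutions at points where $a=r$, for a small number $r\in(0,\frac12)$. The number $r$ is chosen first, and $\ve$ is then taken small depending on $r$. All other parameters range over fixed compact sets. The constants in $O(\cdot)$ and the constants $C$ are independent of $r$ and $\ve$, while those in $O_r(\cdot)$ may depend on $r$. The symbol $o(1)$ denotes a quantity which tends to zero as $\ve\to0$ for fixed $r$. All estimates are uniform in the parameters.

\section{The local structure of solutions near the product}

\begin{theorem}\label{left}
For parameters $(\beta,\ell)$, consider the solution which closes at $t=0$ with
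\[
a(0)=0,\qquad \psi(0)=\ve\beta,\qquad \kappa(0)=\ve\ell .
\]
It extends to a time near $\pi-\arcsin r$ at which $a=r$ and $A<-\frac12$. Its data at that time depend continuously on $(\beta,\ell)$, and satisfy $\psi/\ve=\beta+o(1)$ and
\[
\Big(\frac N\ve,\ \frac\kappa\ve,\ \frac P{\ve^2}\Big)
=\Big(-\frac{3\pi}8\beta,\ \ \ell-\frac23\beta,\ -\frac{3\pi}8\beta(\ell+2)\Big)+O(r)+o(1).
\]
\end{theorem}

\begin{proof}
The conditions $D_1=D_2=0$, $w=1-\ve\beta$ and $\kappa=\ve\ell$, together with \eqref{E}, determine curvatures at $t=0$ to which Lemma \ref{close} applies. In the variable $\sigma=a^2$, the system \eqref{linear} becomes
\[
2\sigma\frac{dX_j}{d\sigma}=-3X_j+hY_j,\qquad 2\sigma\frac{dY_j}{d\sigma}=-\nu_jX_j+(1+\ve)hY_j,
\]
where $h=\sigma(1-w)/(1-\sigma K_{11})$ and $K_{11}=\ve(1-w)-E_1+D_1$. This system is analytic in $\ve$ near $0$, and so is \eqref{first} where $a>0$. For $\ve=0$ the solution is $a=\sin t$, $\psi=D_1=D_2=\kappa=0$.

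Fix $t_1\in(\pi-\arcsin r,\pi)$. By Lemma \ref{BB} and smooth dependence on parameters, the solution exists on $[0,t_1]$. On this interval $a-\sin t$, $A-\cos t$, $\psi$, $D_1$, $D_2$ and $\kappa$ are $O_r(\ve)$. By \eqref{E},
\[
E_1=-1+O_r(\ve),\qquad E_2=1+O_r(\ve).
\]
So \eqref{first} gives $P=O_r(\ve^2t^5)$. Hence $D_2=O_r(\ve^2)$ and $\psi=\ve\beta+O_r(\ve^2)$. Put $I(t)=\int_0^t\sin^4u\,du$. Using \eqref{first} again, and then \eqref{Esum}, we find that up to errors $O_r(\ve)$
\[
\begin{gathered}
\frac N\ve=-\beta I(t),\qquad \frac\kappa\ve=\ell-\frac\beta3(1-\cos t),\\
\frac{P'}{\ve^2}=-\frac{\beta^2}3I(t)\sin t-\beta\Big(\ell+2-\frac\beta3(1-\cos t)\Big)\sin^4t .
\end{gathered}
\]
Since
\[
I(\pi)=\int_0^\pi I(t)\sin t\,dt=\int_0^\pi(1-\cos t)\sin^4t\,dt=\frac{3\pi}8,
\]
the leading terms of $N/\ve$, $\kappa/\ve$ and $P/\ve^2$ take the stated values at $t=\pi$. The solution crosses $a=r$ transversally at a time $\pi-\arcsin r+o(1)$, and the theorem follows.
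\end{proof}

\section{The local structure of solutions near the round sphere}

Here the solution has to be followed over an interval of length about $\frac\pi2\sqrt q$, and we use the linear systems \eqref{linear} to control it. Let
\[
m(a)=e^{a^2/2}\int_a^\infty e^{-u^2/2}\,du,\qquad m_0=m(0)=\sqrt{\pi/2}.
\]
Then $m'=am-1$, so $m=m_0-a+O(a^2)$ near $0$. Also $am\to1$ as $a\to\infty$.

\begin{theorem}\label{right}
For parameters $(c,\zeta)$, put $c_1=\frac12m_0c+\frac13r^{3/2}\zeta$ and $c_2=c$. Consider the solution for $t<0$ which closes at $t=0$ with
\[
b(0)=0,\qquad X_j(0)=c_j\ve^{1+j/2},\qquad Y_j(0)=0\qquad(j=1,2).
\]
It extends backwards to a time $t_1$ at which $a=r$ and $A>\frac12$. Its data at $t_1$ depend continuously on $(c,\zeta)$, and satisfy $|\psi-1|\le C\ve r^{-3/2}$ and
\[
\Big(\frac N\ve,\ \frac\kappa\ve,\ \frac P{\ve r^{3/2}}\Big)
=\Big(\frac32m_0c,\ \frac c3,\ \zeta\Big)+O(r^{1/2})+o(1).
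\]
If $c_1\neq0$, then $X_1\ne0$ and $0<Y_1/X_1<1$ on $(t_1,0)$.
\end{theorem}

\begin{proof}
The conditions at $t=0$ determine curvatures with $E_1=E_2=0$, $w=O(\ve^{3/2})$ and $D_1=O(\ve^2)$. Thus $K_{01}$ and $K_{11}$ equal $\ve+O(\ve^2)$ there, and Lemma \ref{close} applies. The number $a_*=a(0)$ satisfies $\ve a_*^2=1+O(\ve)$. Since $A(0)=0$ and $A'(0)<0$, there is a maximal nonempty interval $(t_1,0)$ on which the solution exists and
\begin{equation}\label{boot}
a>r,\qquad 0<A<\sqrt{3/2},\qquad |w|<1/4 .
\end{equation}
On this interval we use $a$ as the variable. Then \eqref{linear} becomes
\begin{equation}\label{lina}
\frac{dX}{da}=-\frac{3X}a+\Theta Y,\qquad \frac{dY}{da}=-\frac{\nu_jX}a+(1+\ve)\Theta Y,
\end{equation}
where $\Theta=F/A=a(1-w)/A^2\ge a/2$.

\smallskip
\noindent\emph{Step 1: the linear estimate.}
By Lemma \ref{BB}, the linear system \eqref{linear} has a unique analytic solution $(X,Y)$ with value $(1,0)$ at $t=0$, and $(X_j,Y_j)=c_j\ve^{1+j/2}(X,Y)$. The ratio $\rho=Y/X$ vanishes at $a_*$ and satisfies
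\[
\frac{d\rho}{da}=\frac{3\rho-\nu_j}a+\Theta\rho(1+\ve-\rho).
\]
The right side is negative when $\rho\le0$. It is positive when $\rho=\min\{2/3,\,13/a^2\}$, because $\nu_j\le2$ and $\Theta\ge a/2$. This minimum is a nonincreasing function of $a$. Therefore
\begin{equation}\label{ratio}
0<\rho<\min\{2/3,\ 13/a^2\}\qquad\text{for } a<a_* .
\end{equation}
In particular $X$ never vanishes, since $Y$ would vanish with it. For $Z=(1+\ve)X-Y$ the coefficient $\Theta$ drops out of \eqref{lina}, and
\begin{equation}\label{Z}
\frac{d\log Z}{d\log a}=-\frac{3+3\ve-\nu_j}{1+\ve-\rho}=-j+O(\ve+a^{-2}).
\end{equation}
Integrating from $a_*$, we obtain
\begin{equation}\label{size}
\ve^{j/2}a^jX=\exp O\big(\ve+\ve\log(a_*/a)+a^{-2}\big).
\end{equation}

\smallskip
\noindent\emph{Step 2: the solution reaches $a=r$.}
By \eqref{ratio} and \eqref{size}, $|X_j|+|Y_j|=O_r(\ve a^{-j})$. Hence $w=O_r(\ve/a)$. Since $\ve a\le1$, \eqref{invert} gives $|D_1|+|E_1|=O_r(\ve/a^2)$. Consequently
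\[
A^2=1-a^2K_{11}=1-\ve a^2+O_r(\ve),\qquad K_{01}=\ve\big(1+O_r(a^{-2})\big).
\]
Where $\ve a^2\ge\frac12$ we have $A'=-aK_{01}<0$, so $A$ increases as $t$ decreases. Where $\ve a^2\le\frac12$ we have $A^2\ge\frac13$. Thus $A$ has a positive lower bound away from $t=0$, and $t_1$ is finite. Near $t_1$ the function $F$ and all the curvatures are bounded, so the solution extends past $t_1$. The inequalities for $A$ and $w$ in \eqref{boot} are still strict there. Hence $a(t_1)=r$ and $A(t_1)=1+O_r(\ve)$. The crossing is transversal, so the data depend continuously on the parameters.

\smallskip
\noindent\emph{Step 3: the limit.}
As $\ve\to0$, we have $\Theta\to a$ uniformly on compact subsets of $[r,\infty)$. By \eqref{ratio} and \eqref{size}, the functions $\ve^{j/2}(X,Y)$ subconverge to a bounded solution of
\[
\frac{dX}{da}=-\frac{3X}a+aY,\qquad \frac{dY}{da}=-\frac{(3-j)X}a+aY
\]
with $a^jX\to1$ as $a\to\infty$. There is only one such solution, because the Wronskian of two independent solutions is a nonzero multiple of $a^{-3}e^{a^2/2}$. By direct substitution, it is
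\[
\frac{(a^2+3,\ 2)}{a^3}\quad(j=1),\qquad
\frac{\big(3a+(3-a^2)m,\ a+(1-a^2)m\big)}{2a^3}\quad(j=2).
\]
For $\ve=0$, the relations \eqref{E} and \eqref{invert} read
\[
\begin{gathered}
D_1=X_2,\qquad D_2=X_1-X_2,\\
w=Y_1-X_1+X_2-2Y_2,\qquad \kappa=\tfrac23X_1-Y_1-\tfrac13X_2+Y_2 .
\end{gathered}
\]
Thus at $a=r$, up to errors $o(1)$,
\[
\begin{aligned}
N/\ve&=\tfrac12c\big(3r+(3-r^2)m(r)\big)=\tfrac32m_0c+O(r^2),\\
P/\ve&=c_1(3+r^2)-N/\ve=r^{3/2}\zeta+O(r^2),\\
\kappa/\ve&=\frac{2c_1-c\,m(r)}{3r}=\frac c3+O(r^{1/2}),\\
w/\ve&=\frac{c\big(r+(1+r^2)m(r)\big)-2c_1(1+r^2)}{2r^3}=O(r^{-3/2}).
\end{aligned}
\]
Now \eqref{constraint} gives $|A-1|\le C\ve/r$, and the bound for $\psi=(1-w)/A$ follows. The last assertion is contained in \eqref{ratio}.
\end{proof}

\begin{remark}
The bound $0<\rho<2/3$ uses only $\Theta>0$. Suppose that a solution on $\Sp^n$ has $a'>0>b'$ between its two ends. By the first equality in \eqref{Z}, $X$ is then bounded away from zero. Since $X_1=X_2=0$ where $a=0$, all $X_j$ and $Y_j$ vanish, and the metric is round. So a solution which is not round must lose this monotonicity somewhere.
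\end{remark}

\section{The local structure of solutions with a thin neck}

Let $(\mu,k,\eta)$ range over a compact subset of $(0,\infty)\times\mathbb R\times\mathbb R^2$, and put $\delta=\frac23\ve\mu$. In this section we study the solution with
\begin{equation}\label{neckdata}
a=\delta,\qquad A=0,\qquad \kappa=\ve k,\qquad (\psi,D_2)=\eta\qquad\text{at } t=0 .
\end{equation}
The value of $N$ is determined by \eqref{constraint}, so that
\begin{equation}\label{N0}
N(0)=\ve\mu+O(\ve^3),\qquad P(0)=O(\ve^3).
\end{equation}
Define $u$ by $du=dt/a$ and $u(0)=0$, and denote $d/du$ by a dot. We eliminate $N$ from \eqref{first} by means of \eqref{constraint}. As long as $A,\psi,D_2,\kappa$ stay bounded, the result is $\dot a=aA$, $\dot\kappa=O(a^2)$ and
\begin{equation}\label{neck}
\begin{gathered}
\dot A=\tfrac12(1-A^2)+O(a^2),\qquad \dot\psi=-D_2+O(a^2),\\
\dot D_2=-3AD_2+\tfrac12(1-A^2)\psi+O(a^2).
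\end{gathered}
\end{equation}
Let $(\bar a,\bar A,\bar\psi,\bar D_2)$ solve these equations without the error terms, with the same initial values. Then
\[
\bar a=\delta\cosh^2(u/2),\qquad \bar A=\tanh(u/2),
\]
which is the three-dimensional Schwarzschild metric. The pair $(\bar\psi,\bar D_2)$ solves a linear system which does not involve $\delta$.

\begin{lemma}\label{model}
The limits $\bar\psi(\pm\infty)$ exist, and the linear map $L\eta=(\bar\psi(-\infty),\bar\psi(+\infty))$ is an isomorphism of $\mathbb R^2$.
\end{lemma}

\begin{proof}
As $u\to\pm\infty$, the coefficients of the linear system differ by $O(e^{-|u|})$ from those of $\dot\psi=-D_2$, $\dot D_2=\mp3D_2$. By Gronwall's inequality its solutions are bounded. The equations then give
\begin{equation}\label{expo}
\bar D_2=O(e^{-|u|}),\qquad \bar\psi=\bar\psi(\pm\infty)+O(e^{-|u|}).
\end{equation}
Suppose that $L\eta=0$. Inserting \eqref{expo} into the equations once more, we see that $\bar D_2$ and $\bar\psi$ are $O(e^{-2|u|})$. The function $\varphi=\bar a\bar\psi$ satisfies $\ddot\varphi+\bar A\dot\varphi=2\bar A^2\varphi$, and hence
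\[
\frac d{du}(\bar a\varphi\dot\varphi)=\bar a\big(\dot\varphi^2+2\bar A^2\varphi^2\big).
\]
Since $\bar a\varphi\dot\varphi\to0$ at both ends, $\varphi$ vanishes. Thus $\eta=0$.
\end{proof}

\begin{lemma}\label{rough}
If $r$ is small, the solution \eqref{neckdata} exists on an interval $[t_-,t_+]$ around $0$, with $a(t_\pm)=r$ and $\pm A(t_\pm)>\frac12$. On this interval $A,\psi,D_2,\kappa$ are $O(1)$, and
\begin{equation}\label{comparable}
a\le r,\qquad C^{-1}(\ve+|t|)\le a\le C(\ve+|t|).
\end{equation}
Also $A\ge-\frac12$ on $[0,t_+]$. The data at $t_\pm$ depend continuously on the parameters, and
\[
\big(\psi(t_-),\psi(t_+)\big)=L\eta+O(r^2)+o(1).
\]
\end{lemma}

\begin{proof}
By reflection in $t$ it suffices to treat $u\ge0$. Put $v=(A-\bar A,\psi-\bar\psi,D_2-\bar D_2)$. Consider the maximal interval starting at $0$ on which
\[
\bar a\le2r,\qquad |v|\le\bar a,\qquad a\le2\bar a,\qquad |\kappa|\le1 .
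\]
There \eqref{neck} gives $\dot v=\mathcal A(u)v+O(\bar a^2)$, where $\mathcal A$ is the linearization along the model solution. By \eqref{expo}, $\mathcal A(u)$ differs by $O(e^{-u})$ from a constant matrix with eigenvalues $-1,0,-3$. So its forward propagator is uniformly bounded. Since $\int_0^u\bar a^2\le C\bar a^2(u)$, we get
\[
|v|+|\kappa-\ve k|+|\log(a/\bar a)|\le C\bar a^2 .
\]
For small $r$ this improves the last three assumptions, so the interval continues until $\bar a=2r$. Where $\bar a\ge r/2$ we have $e^{-u}=o(1)$ and $A>\frac12$. Thus $a$ takes the value $r$ exactly once, and does so transversally. Finally, \eqref{comparable} holds because $\delta+\int_0^u\bar a$ is comparable to $\bar a(u)$.
\end{proof}

The next theorem shows that $N$, $P$ and $\kappa$ hardly change along a neck which joins the two models of Sections 4 and 5.

\begin{theorem}\label{middle}
Let $C_0$ be given, and let $r$ be small. Assume that
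\begin{equation}\label{ends}
|\psi(t_-)|+|\psi(t_+)-1|\le C_0\ve r^{-3/2}.
\end{equation}
Then
\[
\Big(\frac N\ve,\frac\kappa\ve\Big)(t_\pm)=(\mu,k)+O(r^{1/2}),\qquad
P(t_+)=O(\ve r^2),\qquad P(t_-)=O(\ve^2r^{1/2}).
\]
\end{theorem}

\begin{proof}
We work on each of the two half intervals separately. Put $e=|\psi|$ on $[t_-,0]$, and $e=|\psi-1|+|A-1|$ on $[0,t_+]$. In both cases $|\psi w|\le Ce$. On the half interval under consideration, let
\[
M=\ve^{-1}\sup\big(|N|+|\kappa|+a|D_2|+ae\big),\qquad H=1+Mr .
\]
By \eqref{E} and \eqref{first},
\[
|N'|+|P'|\le Ca|N|+CM\ve a^3,\qquad |\kappa'|\le CM\ve .
\]
Since $|t_\pm|\le Cr$, it follows from \eqref{N0} that
\begin{equation}\label{drift}
|N-\ve\mu|+|\kappa-\ve k|\le CM\ve r+C\ve^3 .
\end{equation}
Thus $|N|+|\kappa|\le CH\ve$ and $|P'|\le CH\ve a$. By \eqref{N0} and \eqref{comparable},
\begin{equation}\label{Pbound}
|P|\le CH\ve a^2,\qquad\text{that is,}\qquad a|D_2|\le CH\ve .
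\end{equation}
Hence $|\psi'|\le CH\ve a^{-2}$. Integrating from the outer endpoint gives $a|\psi-\psi(t_\pm)|\le CH\ve$. On $[0,t_+]$ we have $|w|\le Ce$ and $A\ge-\frac12$, so \eqref{constraint} also gives $a|A-1|\le CH\ve$. Together with \eqref{ends}, these estimates yield
\[
M\le C(1+Mr)+C_0r^{-1/2}.
\]
For small $r$ we conclude that $M=O(r^{-1/2})$ and $H=O(1)$. Now \eqref{drift} and \eqref{Pbound} give the assertions on $N$, $\kappa$ and $P(t_+)$.

Finally, the same estimates and \eqref{Esum} show that $a^3|E_1+E_2|\le C\ve$. On $[t_-,0]$ we therefore have
\[
|P'|\le C\ve a|\psi|\le C\ve^2M .
\]
Thus $|P(t_-)|\le C\ve^3+C\ve^2Mr=O(\ve^2r^{1/2})$.
\end{proof}

\section{Construction of metrics with harmonic curvature on spheres}

We now choose the parameters so that the three solutions fit together.

\medskip
\noindent\textbf{Proof of Theorems \ref{main} and \ref{precise}.}
For $z=(\beta,\ell,\mu,k,c,\zeta)\in\mathbb R^6$, put
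\[
\Phi(z)=\Big(\mu+\frac{3\pi}8\beta,\ \ k-\ell+\frac23\beta,\ \ \frac{3\pi}8\beta(\ell+2),\ \ \mu-\frac32m_0c,\ \ k-\frac c3,\ -\zeta\Big).
\]
Where $\beta\ne0$, we can divide the third component by $\beta$, and $\Phi=0$ becomes an affine system. It says that
\[
\ell=-2,\quad \zeta=0,\quad \beta=-\frac{8\mu}{3\pi},\quad c=\frac{2\mu}{3m_0},\quad
k=\frac{16\mu}{9\pi}-2=\frac{2\mu}{9m_0}.
\]
The last equality is the balancing condition. The system has a unique solution $z_*$, for which
\begin{equation}\label{mu}
\mu=\mu_*=\frac{9\pi}{8-\sqrt{2\pi}}>0 .
\end{equation}
In particular $\beta\neq0$ at $z_*$, and $J=d\Phi(z_*)$ is invertible. The sign in \eqref{mu} is essential, since the radius of the neck is $\frac23\ve\mu$.

Choose a closed ball $B$ of small radius $\varrho$ about $z_*$, on which $\mu>0$, $c>0$ and
\begin{equation}\label{newton}
|z-J^{-1}\Phi(z)-z_*|\le\varrho/2 .
\end{equation}
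Let $\Pi:\mathbb R^6\to B$ be the nearest point projection, and let $Q\subset\mathbb R^2$ be the closed unit disc about $(0,1)$. For $(z,\theta)\in B\times Q$, consider the solutions of Theorems \ref{left} and \ref{right}, and the solution \eqref{neckdata} with $\eta=L^{-1}\theta$. The parameters range over compact sets which do not depend on $r$ or $\ve$.

For a quantity $f$, let $[f]_-$ be its value on the neck at $t_-$ minus its value at the endpoint in Theorem \ref{left}. Define $[f]_+$ in the same way, using $t_+$ and Theorem \ref{right}. The maps
\[
\Psi=\big([\psi]_-,[\psi]_+\big),\qquad
G=\Big(\frac{[N]_-}\ve,\frac{[\kappa]_-}\ve,\frac{[P]_-}{\ve^2},\frac{[N]_+}\ve,\frac{[\kappa]_+}\ve,\frac{[P]_+}{\ve r^{3/2}}\Big)
\]
are continuous on $B\times Q$. By Theorems \ref{left} and \ref{right} and Lemma \ref{rough},
\begin{equation}\label{Psi}
\Psi=\theta-(0,1)+O(r^2)+o(1).
\end{equation}
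At any point where $\Psi=0$, the same two theorems show that \eqref{ends} holds, with $C_0$ independent of $r$ and $\ve$. So Theorem \ref{middle} applies, and
\begin{equation}\label{G}
G=\Phi(z)+O(r^{1/2})+o(1)\qquad\text{wherever }\Psi=0 .
\end{equation}

Fix $r$ small, and then let $\ve=1/q$ be sufficiently small. By \eqref{Psi}, the continuous map
\[
(z,\theta)\longmapsto\big(\Pi(z-J^{-1}G),\ \theta-\Psi\big)
\]
sends $B\times Q$ into itself. By Brouwer's theorem it has a fixed point. At this point $\Psi=0$, so \eqref{newton} and \eqref{G} show that $z-J^{-1}G$ lies in $B$. Hence $z=z-J^{-1}G$, that is, $G=0$.

Thus $a,\psi,N,P,\kappa$ agree at both junctions. Equation \eqref{constraint} is quadratic in $A$, and the sum of its roots is $r^2\psi=O(r^2)$. The two values of $A$ at a junction have the same sign and modulus greater than $\frac12$, so they are equal. Therefore the Cauchy data agree. After translations in $t$, the three pieces form a single solution on an interval $[0,T]$. It has $a,b>0$ in the interior, and it closes at both ends with $a(0)=0$ and $b(T)=0$. The map
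\[
(t,p_1,p_2)\longmapsto\Big(\sin\frac{\pi t}{2T}\,p_1,\ \cos\frac{\pi t}{2T}\,p_2\Big),\qquad p_1\in\Sp^2,\quad p_2\in\Sp^q,
\]
identifies it with a smooth $O(3)\times O(q+1)$-invariant metric on the standard sphere $\Sp^{q+3}$. This metric has harmonic curvature, and $R>0$ by \eqref{norm}.

Since $c>0$ on $B$ and $r$ is small, the numbers $c_1,c_2$ in Theorem \ref{right} are positive. So $X_1=\lambda_1-\lambda_0$ is positive at $t=T$, while it vanishes at $t=0$. Hence the Ricci eigenvalues are not constant, and the Ricci tensor is not parallel. Likewise $X_2(T)>0$, so the Weyl tensor is not zero. This proves Theorem \ref{main}.

The last assertion of Theorem \ref{right} gives $\lambda_0<\lambda_2<\lambda_1$ on an interval, which is Theorem \ref{precise}(i). By \eqref{neck}, $a$ has a strict local minimum $\frac23\ve\mu$ at the centre of the neck. The metric $\ve g$ has scalar curvature $n(n-1)$, and for it this minimum is $\frac23\mu\,q^{-3/2}$. The construction works for every small $\varrho$ once $q$ is large enough. We may therefore let $\varrho$ tend to zero slowly as $q\to\infty$. Then $\mu\to\mu_*$, and (ii) follows from \eqref{mu}.
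\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{BE} M. Berger and D. Ebin, \emph{Some decompositions of the space of symmetric tensors on a Riemannian manifold}, J. Differential Geom. \textbf{3} (1969), 379--392.

\bibitem{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem{Bh} C. B\"ohm, \emph{Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces}, Invent. Math. \textbf{134} (1998), 145--176.

\bibitem{Bo} J.-P. Bourguignon, \emph{Les vari\'et\'es de dimension $4$ \`a signature non nulle dont la courbure est harmonique sont d'Einstein}, Invent. Math. \textbf{63} (1981), 263--286.

\bibitem{De1} A. Derdzi\'nski, \emph{Classification of certain compact Riemannian manifolds with harmonic curvature and non-parallel Ricci tensor}, Math. Z. \textbf{172} (1980), 273--280.

\bibitem{De2} A. Derdzi\'nski, \emph{On compact Riemannian manifolds with harmonic curvature}, Math. Ann. \textbf{259} (1982), 145--152.

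\bibitem{De3} A. Derdzi\'nski, \emph{Riemannian metrics with harmonic curvature on $2$-sphere bundles over compact surfaces}, Bull. Soc. Math. France \textbf{116} (1988), 133--156.

\bibitem{DP1} A. Derdzi\'nski and P. Piccione, \emph{Maximally-warped metrics with harmonic curvature}, arXiv:1812.06027.

\bibitem{DP2} A. Derdzi\'nski and P. Piccione, \emph{Harmonic-curvature warped products over surfaces}, arXiv preprint, 2022.

\bibitem{Kim} J. Kim, \emph{On a classification of $4$-d gradient Ricci solitons with harmonic Weyl curvature}, J. Geom. Anal. \textbf{27} (2017), 986--1012.

\bibitem{Ku} N. H. Kuiper, \emph{On conformally-flat spaces in the large}, Ann. of Math. \textbf{50} (1949), 916--924.

\bibitem{Li} F. Li, \emph{Rigidity of complete gradient steady Ricci solitons with harmonic Weyl curvature}, arXiv preprint, January 2021.

\bibitem{LP} X. Li and P. Petersen, \emph{Tachibana's theorem revisited}, arXiv:2609.36226.

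\bibitem{Ma} L. Mazzieri, \emph{Generalized connected sum construction for nonzero constant scalar curvature metrics}, Comm. Partial Differential Equations \textbf{33} (2008), 1--17.

\bibitem{Ob} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971), 247--258.

\bibitem{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Ta} S. Tachibana, \emph{A theorem on Riemannian manifolds of positive curvature operator}, Proc. Japan Acad. \textbf{50} (1974), 301--302.

\end{thebibliography}

\end{document}
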